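\documentclass{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Reflection Positivity and Spin Liquids at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a spin-$\frac12$ Heisenberg antiferromagnet in three dimensions, with isotropic two-body exchange of finite range, that is a quantum spin liquid at all sufficiently low temperatures. Its spin correlations decay exponentially, and its Gibbs state is long-range entangled. We prove the same entanglement for a three-dimensional Kitaev model at all positive couplings, and for an open set of nearby exchange interactions. At high temperature these Gibbs states are separable, so each model has a transition at a positive temperature. The proof combines reflection positivity for Majoranas with reflection positivity for spins.
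\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a Heisenberg antiferromagnet can be a quantum spin liquid at positive temperature. In \S\ref{s:H} we define a Hamiltonian
\[
H=\sum_{i,j}J_{ij}\,\bs_i\cdot\bs_j\,,\qquad J_{ij}\geqslant0\,,
\]
for spins $\frac12$ on a three-dimensional lattice of side $L$. The couplings are periodic, have finite range, and do not depend on $L$. The main result, Theorem~\ref{t:main} in \S\ref{s:main}, says that at every sufficiently low temperature the Gibbs state $\rho_\beta$ obeys
\begin{equation}\label{e:intro}
\tfrac12\|\rho_\beta-\tau\|_1\geqslant 1-3L^3e^{-r}-\left(\tfrac{23}{24}\right)^{\lfloor L/250r\rfloor^3}.
\end{equation}
Here $\tau$ is any mixture of states prepared from product states by operations of range $r$. In \S\ref{s:mag} we show that the model has no magnetic order. The bound \eqref{e:intro} also holds for a nearest-neighbor Kitaev model with small reflection-positive perturbations, including Heisenberg exchange.

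Reflection positivity enters twice. For Majoranas it shows that the energy of a vortex loop grows with its length, even when the Majoranas are gapless. For spins it turns an estimate on the energy \emph{per unit volume} into a bound on the probability of each individual loop. Only this crude estimate has to survive a perturbation. We therefore need no spectral gap, no conserved fluxes, and no convergent expansion around the solvable model.

Anderson proposed that a Heisenberg antiferromagnet might have a liquid ground state \cite{And}. Kitaev found a solvable liquid with anisotropic exchange, written in terms of Majoranas \cite{Kit}. Its ground-state flux is fixed by Lieb's theorem \cite{Lieb,MN}. Jaffe and Pedrocchi established reflection positivity for interacting Majoranas \cite{JP}, and with Chesi and Loss they applied it to vortices in spin systems \cite{CJLP}. Goller and Porta used chessboard estimates to bound the energy of vortices in a planar gauge theory with fermions \cite{GP}. In three dimensions the vortices of Kitaev models form loops \cite{MS}, and simulations and physical arguments indicate a transition at positive temperature \cite{NUM,KAV,Esch}. We know of no proof of this transition.

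Long-range entanglement is fragile under heating. It is absent at every positive temperature in the three-dimensional toric code \cite{Has}. The closest earlier result is due to Zhou, Cheng, Rakovszky, von Keyserlingk and Ellison \cite{Zhou}. They showed that it survives in the \emph{fermionic} toric code, whose Hamiltonian is a sum of commuting many-body terms. We follow their strategy of removing short vortex loops and then appealing to Fermi statistics. Lemma~\ref{l:stat} is a quantitative form of the statistics argument of \cite{LW,LLY}. The use of singlet tetrahedra as qubits, coupled in second order, comes from \cite{Wang,CM}, and simulation with an extensive error comes from \cite{BDLT}. What is new here is control of the thermal state of non-commuting two-body Hamiltonians, including ones with full rotation symmetry.

\section{Definitions and Basic Properties}

\subsection{The Lattice}
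Let $\Lambda=(\mathbb Z/L\mathbb Z)^3$, with $L$ a large multiple of $4$. We call its points \emph{cells}, and measure distances between cells in the maximum norm. Constants $C$ never depend on $L$ or $\beta$.

The graph $\Gamma_1$ has four vertices $(x,0),\dots,(x,3)$ in each cell $x$. For $j=1,2,3$, join $(x,0)$ to $(x,j)$ by a bond of color $j$. Join $(x,j)$ to $(x+e_j,j)$ by a bond of color $j+1$ if $x_j$ is even, and of color $j+2$ if $x_j$ is odd. Colors are read modulo $3$. Every vertex meets one bond of each color.

The graph $\Gamma_3$ arises from $\Gamma_1$ by replacing each bond $\{v,w\}$ of color $a$ by a path $v,(v,a),(w,a),w$. The new vertex $(v,a)$ belongs to the cell of $v$.

In both graphs $\Gamma_k$ each cell is a tree. The bonds between different cells, which we call \emph{outer}, correspond to the edges of $\Lambda$. So the cycles of $\Gamma_k$ and of $\Lambda$, taken modulo $2$, are in bijection. A plaquette $p$ of $\Lambda$ gives a cycle of length $n_0=12k$. These are the only shortest cycles. Indeed a contractible cycle in $\Lambda$ has at least four edges and four corners, and each corner costs two more bonds of $\Gamma_1$.

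A reflection $\vartheta$ in a pair of planes $x_j\in\{a+\frac12,\,a+\frac12+\frac L2\}$, with $a$ an integer, acts on the cells. It preserves both graphs and the colors. It exchanges two halves of the lattice, labelled $\pm$, and each bond between the halves has the form $\{v,\vartheta v\}$.

\subsection{Bond Operators and Vortices}
For $\Gamma_1$, put a spin $\frac12$ at each vertex, and set $B_e=\sigma_v^a\sigma_w^a$ for a bond $e=\{v,w\}$ of color $a$. For $\Gamma_3$, put a qubit with Pauli matrices $X,Z$ at each vertex $(v,a)$, and set
\begin{equation}\label{e:B3}
B_{\{v,(v,a)\}}=-X_{v,a}Z_{v,a+1}\,,\qquad B_{\{(v,a),(w,a)\}}=-Z_{v,a}Z_{w,a}\,.
\end{equation}
In both cases the $B_e$ are self-adjoint unitaries, and $B_eB_f=(-1)^{|e\cap f|}B_fB_e$. Let $B_\alpha$ be the product over a set $\alpha$ of bonds, in some order. Let $\partial\alpha$ be the set of vertices of odd degree in $\alpha$. Then
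\begin{equation}\label{e:comm}
B_\alpha B_{\alpha'}=(-1)^{|\partial\alpha\cap\partial\alpha'|}\,B_{\alpha'}B_\alpha\,.
\end{equation}
For a plaquette with consecutive bonds $e_1,\dots,e_{n_0}$, define
\[
W_p=-B_{e_1}\cdots B_{e_{n_0}}\,,\qquad \cN=\sum_p\tfrac12(1-W_p)\,.
\]
Each $W_p$ is a self-adjoint unitary, supported in the four cells of $p$, and it commutes with every $B_e$. We call $p$ a \emph{vortex} if $W_p=-1$.

For an outer bond $e$, arising from a bond of color $a$ at $v$, let $F_e$ be $\sigma^a_v$ or $Z_{v,a}$ in the two cases. This operator anticommutes with the product $B_\alpha$ over a cycle if and only if $e\in\alpha$.

\subsection{States of Range $r$}
Attach an arbitrary finite-dimensional ancilla to each cell. Let $\Omega$ be a unit vector that is a product over the cells. Let $U$ be a unitary such that $U^*OU$ is supported within distance $r$ of the support of $O$, for every $O$. Restrict the state $U\Omega$ to the spins, and let $\mathcal S_r$ be the convex hull of all states obtained in this way. It contains the output of every circuit of $r$ layers of channels on neighboring cells, applied to any mixture of product states.

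\section{Hamiltonians}\label{s:H}

\subsection{The Kitaev Model}
On either graph let
\[
H_K=\sum_eK_eB_e\,.
\]
On $\Gamma_1$ we take $K_e=K_a>0$ for the bonds of color $a$. This is Kitaev's interaction. On $\Gamma_3$ we take $K_e=1$.

\subsection{The Heisenberg Antiferromagnet}
Replace each qubit $q=(v,a)$ of $\Gamma_3$ by a tetrahedron of four spins $\bs_1,\dots,\bs_4$, so that a cell has $48$ spins. The operator $h_q=\frac18(\bs_1+\dots+\bs_4)^2$ has eigenvalues $0,1,3$. Let $P_q$ project onto its kernel, the two-dimensional space of singlets.

Recall that $\bs_i\cdot\bs_j=2(ij)-1$, where $(ij)$ exchanges two spins. The singlets have a basis in which
\begin{equation}\label{e:swap}
(12)=Z\,,\qquad (13)=-\tfrac12Z+\tfrac{\sqrt3}2X\,,\qquad (23)=-\tfrac12Z-\tfrac{\sqrt3}2X\,.
\end{equation}
Identify $\mathbb C^{16}$ with $\mathbb C^2\otimes\mathbb C^8$ in such a way that the singlets are $\mathbb C^2\otimes|0\rangle$. Then $X_q$, $Z_q$, $B_e$, $W_p$ and $H_K$ act on the whole spin space, and they commute with all the $P_q$.

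In each tetrahedron define the vector operators
\[
\mathbf Z=\tfrac12(\bs_1+\bs_2)\,,\qquad \mathbf X=(24\sqrt3)^{-1/2}\,(6\bs_1+2\bs_2+3\bs_3)\,.
\]
With $\xi=75/(24\sqrt3)$, the relations \eqref{e:swap} give
\begin{equation}\label{e:squares}
P\,\mathbf Z^2P=(1+Z)P\,,\qquad P\,\mathbf X^2P=(\xi+X)P\,.
\end{equation}
For the two kinds of bonds in \eqref{e:B3}, let $y_e$ be $\mathbf X_{v,a}\cdot\mathbf Z_{v,a+1}$ and $\mathbf Z_{v,a}\cdot\mathbf Z_{w,a}$ respectively. For $\lambda>0$ set
\begin{gather}
H_\lambda=H_0+\lambda V_1+\lambda^2V_2\,,\label{e:Hl}\\
H_0=\sum_qh_q\,,\qquad V_1=\sum_ey_e\,,\qquad V_2=\tfrac16\sum_q\left(\mathbf X_q^2+(1+\xi)\,\mathbf Z_q^2\right).\notag
\end{gather}
Up to a constant, $H_\lambda=\sum J_{ij}\,\bs_i\cdot\bs_j$ with all $J_{ij}\geqslant0$.

\subsection{Perturbations}
A \emph{perturbation of size $\varepsilon$} is a sum $V=\sum_xV_x$, where $V_x=V_x^*$ is supported within distance $1$ of the cell $x$ and $\|V_x\|\leqslant\varepsilon$. We study the two cases
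\[
\text{(a)}\quad H=H_K+V\ \text{ on }\Gamma_1\,,\qquad\qquad \text{(b)}\quad H=H_\lambda+\lambda^2V\,.
\]
Let $\rho_\beta=e^{-\beta H}/\Tr e^{-\beta H}$, with expectation $\lra{\,\cdot\,}$. For $\beta=\infty$ take the limit.

\smallskip
\noindent\textbf{Assumption on the Couplings:} Extend $\vartheta$ to the antilinear automorphism with $\vartheta(\bs_i)=-\bs_{\vartheta i}$. For every reflection we require that
\begin{equation}\label{e:RP}
H=H_-+\vartheta(H_-)-\sum_\alpha C_\alpha\,\vartheta(C_\alpha)\,,
\end{equation}
where $H_-=H_-^*$ and the $C_\alpha$ are supported in the minus half.

\smallskip
\noindent\textbf{Remark:} If $M$ is a real positive semidefinite matrix, then $\bs_v\cdot M\bs_{\vartheta v}$ has the form of the last term in \eqref{e:RP}, with $C=M^{1/2}\bs_v$. So the assumption holds on $\Gamma_1$ whenever the bonds of color $a$ carry an exchange matrix $M_a\geqslant0$. This includes $H_K$ with added antiferromagnetic Heisenberg exchange, and an open set of symmetric exchange matrices around it. The assumption also holds for $H_\lambda$, since $\mathbf Z_q\cdot\mathbf Z_{\vartheta q}=-\mathbf Z_q\cdot\vartheta(\mathbf Z_q)$.

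\section{Majorana Representation}

Let $u$ be an assignment of signs $u_{vw}=-u_{wv}$ to the bonds of $\Gamma_k$. Define the antisymmetric matrix $A_u$ with entries $K_{\{v,w\}}u_{vw}$, and let
\begin{equation}\label{e:E}
E(u)=-\tfrac12\Tr|A_u|\,,\qquad W_p(u)=-\prod u_{vw}\,,
\end{equation}
where the product follows the cycle of $p$. Write $\cN(u)$ for the number of $p$ with $W_p(u)=-1$. These quantities are invariant under the gauge transformations $u_{vw}\mapsto g_vg_wu_{vw}$, with $g_v=\pm1$.

One vortex-free configuration $u^0$ on $\Gamma_1$ is
\[
u^0_{(x,0),(x,j)}=1\,,\qquad u^0_{(x,j),(x+e_j,j)}=(-1)^{x_1+\dots+x_{j-1}}\,.
\]
On $\Gamma_3$, replace each sign $u^0_{vw}$ by the signs $1,u^0_{vw},1$ along the path from $v$ to $w$.

For any $u$, the number $W_p(u)$ is the product of $u/u^0$ around $p$. Hence \emph{every cube of $\Lambda$ has an even number of vortex faces}.

The next statement is Kitaev's solution, in a form that does not depend on the representation of the $B_e$; compare \cite{CF}. Let $K_{\min}$ and $K_{\max}$ be the extreme couplings.

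\begin{prop}\label{p:maj}
The Hilbert space is an orthogonal sum of sectors, each invariant under all the $B_e$ and labelled by a configuration $u$. In the sector $u$ one has $W_p=W_p(u)$, and the lowest eigenvalue of $H_K$ lies in $[E(u),E(u)+6K_{\max}]$. Some sector is gauge equivalent to $u^0$.
\end{prop}

\begin{proof}
Fix a vertex $o$. For $v\neq o$, let $\gamma_v$ be the product of the $B_e$ along a path from $o$ to $v$, times a phase that makes it self-adjoint. By \eqref{e:comm} the $\gamma_v$ anticommute. Set $m_{vw}=\gamma_v\gamma_w$ and $m_{ov}=-m_{vo}=-i\gamma_v$. Then $c_vc_w\mapsto m_{vw}$ represents the even algebra of a system of Majoranas $c_v$, one for each vertex.

For $e=\{v,w\}$, define $u_{vw}$ by $B_e=-iu_{vw}m_{vw}$. It is a self-adjoint unitary, proportional to a product of bond operators with empty boundary. So it commutes with all the $B_f$, and the sectors are the joint eigenspaces of the $u_{vw}$. The formula for $W_p$ follows because $4$ divides $n_0$.

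In a sector, $H_K$ represents $-\frac i2\sum_{v,w}(A_u)_{vw}c_vc_w$. This has ground-state energy $E(u)$. A representation of the even algebra is a sum of the two representations of fixed parity, and changing the parity costs at most $2\|A_u\|\leqslant6K_{\max}$.

Finally, gauge transform any sector to agree with $u^0$ inside the cells. Apply $F_e$ for each outer bond on which it still differs from $u^0$. The resulting sector has the same products around cycles as $u^0$.
\end{proof}

\section{Reflection Positivity}

Tile $\Lambda$ by $n$ blocks, which are either single cells or cubes of $2\times2\times2$ cells. A \emph{block observable} is an instruction to insert operators, supported in that block, at given imaginary times in $[0,\beta]$. We allow linear combinations and limits of such instructions. If $G$ belongs to one block, let $G^{b}$ be its image in the block $b$ under successive reflections between blocks.

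\begin{prop}[\bf Reflection Positivity for Spins]\label{p:chess}
Assume \eqref{e:RP}. For any block observables $G_b$,
\[
\Big|\Big\langle\prod_bG_b\Big\rangle\Big|\leqslant\prod_b\Big\langle\prod_{b'}G_b^{\,b'}\Big\rangle^{1/n}.
\]
\end{prop}

\begin{proof}
Let $G$ consist of insertions in the minus half. Expand $\lra{G\,\vartheta(G)}$ in a Dyson series in the last term of \eqref{e:RP}. Up to normalization, each integrand has the form $\Tr(Y\vartheta(Y))=|\Tr_-Y|^2$, with $Y$ in the minus half. Hence $\lra{G\,\vartheta(G)}\geqslant0$, as in \cite{DLS,JP}. The stated inequality is the chessboard estimate \cite{FL,FILS}. It follows from this positivity, for all planes between blocks, when the number of blocks along each axis is even.
\end{proof}

For Majoranas we need Lieb's theorem at each frequency separately. Let
\[
F_\omega(u)=\log\det(1+A_u/\omega)\,,\qquad\omega>0\,.
\]
From $\int_0^\infty\log(1+a^2/\omega^2)\,d\omega=\pi|a|$ one obtains, as in \cite{LL},
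\begin{equation}\label{e:int}
E(u)=-\frac1\pi\int_0^\infty F_\omega(u)\,d\omega\,.
\end{equation}

\begin{prop}[\bf Reflection Positivity for Majoranas]\label{p:det}
For each $\omega>0$, the maximum of $F_\omega$ is attained at a vortex-free configuration.
\end{prop}

\begin{proof}
Fix a reflection and use it to identify the two halves. The bonds between the halves are disjoint, so after a gauge transformation
\[
A_u=\begin{pmatrix}A_-&D\\-D&A_+\end{pmatrix},
\]
with $D\geqslant0$ diagonal. Let $Y(A)=D^{1/2}(\omega+A)^{-1}D^{1/2}$. Let $\Psi(A)$ be the real vector whose entries are the minors of $Y(A)$, of all orders, multiplied by $\det(\omega+A)$. Since $Y(A)^T=Y(-A)$, the Schur and Cauchy--Binet formulas give
\begin{align*}
\det(\omega+A_u)&=\det(\omega+A_-)\det(\omega+A_+)\det\big(1+Y(A_+)Y(A_-)\big)\\
&=\Psi(A_-)\cdot\Psi(-A_+)\,.
\end{align*}
The Schwarz inequality yields $2F_\omega(u)\leqslant F_\omega(u^-)+F_\omega(u^+)$. Here $u^-$ has diagonal blocks $(A_-,-A_-)$, and $u^+$ has diagonal blocks $(-A_+,A_+)$.

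In $u^\pm$, the vortices of one half are copied to the other half. For a plaquette that crosses a plane, the two paths inside the halves contribute equal signs, and the two crossing bonds contribute opposite signs. So it is not a vortex of $u^\pm$.

Among the maximizers choose $u$ with the fewest vortices. If it has one, take a plane through it. Then $u^-$ and $u^+$ are maximizers with $\cN(u^-)+\cN(u^+)<2\cN(u)$, a contradiction.
\end{proof}

\begin{prop}[\bf Energy of Vortices]\label{p:gap}
Let $E_K$ be the lowest eigenvalue of $H_K$. There is $\kappa>0$, independent of $L$, such that
\[
H_K\geqslant E_K+\kappa\,\cN-CL^2\,.
\]
\end{prop}

\begin{proof}
By Proposition~\ref{p:maj} it suffices to prove that $E(u)\geqslant E(u^0)+\kappa\,\cN(u)-CL^2$. We split the integral \eqref{e:int} at a large constant $\omega_0\geqslant6K_{\max}$.

For $\omega\geqslant\omega_0$ write
\[
F_\omega(u)=-\sum_{n\ \mathrm{even}}\frac{\Tr A_u^n}{n\,\omega^n}\,,
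\]
and expand the traces over closed walks. A closed walk of length $n<L$ bounds, modulo $2$, a set of plaquettes within distance $n$ of its starting point. Its weights for $u$ and for $u^0$ differ by the product of the $W_p(u)$ over this set. Therefore the traces for $u$ and $u^0$ agree when $n<n_0$. When $n_0<n<L$ they differ by at most $Cn^3(3K_{\max})^n\cN(u)$. When $n=n_0$, only the $2n_0$ walks around each vortex contribute to the difference, so
\[
\Tr A_u^{n_0}-\Tr A_{u^0}^{n_0}=4n_0\sum_{p\ \mathrm{vortex}}\ \prod_{e\in p}K_e\,.
\]
For $n\geqslant L$ use $\|A_u\|\leqslant3K_{\max}$. If $\omega_0$ is large, we conclude that
\[
F_\omega(u)-F_\omega(u^0)\leqslant-2\left(K_{\min}/\omega\right)^{n_0}\cN(u)+CL^3\left(3K_{\max}/\omega\right)^L.
\]
The integral of the last term over $\omega\geqslant\omega_0$ is bounded uniformly in $L$.

For $\omega<\omega_0$, Proposition~\ref{p:det} gives a vortex-free $u^*$ with $F_\omega(u)\leqslant F_\omega(u^*)$. After a gauge transformation, $u^*$ differs from $u^0$ on at most $3L^2$ bonds, which lie on three seams of the torus. So $A_{u^*}-A_{u^0}$ has rank at most $6L^2$. By interlacing of eigenvalues,
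\[
F_\omega(u)-F_\omega(u^0)\leqslant6L^2\log\left(1+9K_{\max}^2/\omega^2\right),
\]
which is integrable. The claim follows with $\kappa=\frac2\pi\int_{\omega_0}^\infty(K_{\min}/\omega)^{n_0}\,d\omega$.
\end{proof}

\section{The Main Result}\label{s:main}

\begin{thm}[\bf Long-Range Entanglement]\label{t:main}
Let $H$ be as in case \textup{(a)}, with any $K_1,K_2,K_3>0$, or as in case \textup{(b)}, with $\lambda>0$ sufficiently small. Assume \eqref{e:RP}, and let the size $\varepsilon$ of $V$ be sufficiently small. Then there are $\beta_0$ and $L_0$ with the following property.

Let $\beta_0\leqslant\beta\leqslant\infty$ and $L\geqslant L_0$. For every cube $\Delta\subset\Lambda$ of side $D$, every integer $r\geqslant1$, and every $\tau\in\mathcal S_r$, the restrictions of the states to $\Delta$ satisfy
\begin{equation}\label{e:main}
\tfrac12\left\|(\rho_\beta-\tau)|_\Delta\right\|_1\geqslant1-3D^3e^{-r}-\left(\tfrac{23}{24}\right)^{\lfloor D/250r\rfloor^3}.
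\end{equation}
\end{thm}

\noindent\textbf{Remark:} The sets $\mathcal S_r$ increase with $r$, so one may replace $r$ by $\max(r,\lceil\sqrt D\,\rceil)$. Thus the trace distance from $\rho_\beta$ to $\mathcal S_r$ tends to $1$ as $L\to\infty$, whenever $r=o(L)$. The bound is local and uniform in $L$, so it passes to infinite-volume limits.

By \cite{BLMT}, the Gibbs state of a spin Hamiltonian with bounded locality, degree and couplings is a mixture of product states for all $\beta$ below a positive constant, independent of the volume. For such $\beta$ the same trace distance is exactly $0$. Hence each of our models has a transition at a positive temperature.

No gap is assumed for the Majoranas. If $K_1=K_2=K_3$, then $A_{u^0}$ annihilates the vector that equals $1$ on all $(x,1)$, equals $-1$ on all $(x,2)$, and vanishes elsewhere.

\smallskip
\noindent\textbf{Remark:} The theorem has limits. Our lattices are designed to have three families of mirror planes, and the hyperhoneycomb lattice of \cite{NUM} is not covered. Perturbations must satisfy \eqref{e:RP}. We do not prove that the free energy is singular at the transition.

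\begin{proof}[Proof of Theorem~\ref{t:main}]
We first show that vortices obey a Peierls bound. We then build loop operators that equal $1$ in the Gibbs state with high probability, and show that they cannot all equal $1$ in a state of short range.

In case (a) let $\cM=\cN$. In case (b) let $P_p$ be the product of the $P_q$ over the four cells of $p$, and set
\[
\cE=\sum_q(1-P_q)\,,\qquad \cM=\cE+\sum_p\tfrac12P_p(1-W_p)\leqslant\cE+\cN\,.
\]
In both cases $\cM$ is a sum of commuting local projections, and it commutes with $H_K$. In case (b) it also commutes with every $h_q$ and $P_q$.

Write $Y^{(s)}=e^{s\cM}Ye^{-s\cM}$. Fix $\mu\geqslant1$ and let $0\leqslant s\leqslant\mu$. If $Y$ is local, meaning that its support has bounded diameter, then $Y^{(s)}$ is local and $\|Y^{(s)}\|\leqslant C_\mu\|Y\|$. Let $E_0$ be the lowest eigenvalue of $H$.

\begin{lem}\label{l:twist}
Given $\mu$, let $\varepsilon$ and $\lambda$ be small and let $L$ be large. Then there are $T=-T^*$ and a constant $\kappa'>0$, independent of $L$, such that $\widetilde H=e^THe^{-T}$ satisfies
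\begin{equation}\label{e:twist}
\operatorname{Re}\widetilde H^{(s)}\geqslant E_0+\kappa'\left(\cM-\tfrac1{32}L^3\right)\quad\text{for }0\leqslant s\leqslant\mu\,,\qquad \|T^{(\mu)}\|\leqslant\tfrac1{32}\mu L^3\,.
\end{equation}
\end{lem}

\begin{proof}
In case (a) take $T=0$ and $\kappa'=\kappa$. We have $\|V^{(s)}\|\leqslant C_\mu\varepsilon L^3$ and $E_0\leqslant E_K+\varepsilon L^3$. So \eqref{e:twist} follows from Proposition~\ref{p:gap}.

In case (b) decompose $y_e=\sum_ny_{e,n}$, with $[H_0,y_{e,n}]=n\,y_{e,n}$. Set
\[
S=\sum_e\sum_{n\neq0}\frac{y_{e,n}}n\,,\qquad V_{1,0}=\sum_ey_{e,0}\,,\qquad T=\lambda S\,.
\]
Then $\|T^{(\mu)}\|\leqslant C_\mu\lambda L^3$ and $[S,H_0]=V_{1,0}-V_1$. Hence
\[
\widetilde H=H_0+\lambda V_{1,0}+\lambda^2(H_2+V)+\mathcal R\,,\qquad H_2=V_2+\tfrac12[S,V_1+V_{1,0}]\,.
\]
The remainder $\mathcal R$ collects the multiple commutators of order at least $\lambda^3$. The $n$-fold commutator of $S^{(s)}$ with a local operator $Y$ has norm at most $n!\,C_\mu^n\|Y\|$, because the $j$-th commutator involves $O(j)$ terms of $S^{(s)}$. So $\|\mathcal R^{(s)}\|\leqslant C_\mu\lambda^3L^3$ for small $\lambda$.

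We compress the terms of $H_2$ to the singlets. Write $y_e=\mathbf O\cdot\mathbf O'$, and let $P$ be the singlet projection for the tetrahedra involved. A vector operator maps singlets to triplets, so $y_eP=y_{e,2}P$ and $y_{e,0}P=0$. Different bonds involve different pairs of tetrahedra, so $Py_ey_fP=0$ for $e\neq f$. Rotation invariance gives $PO^aO^bP=\frac13\delta_{ab}P\mathbf O^2P$. Thus the commutator in $H_2$ contributes, for each bond,
\[
-\tfrac12Py_e^2P=-\tfrac16\,(P\mathbf O^2P)(P\mathbf O'^2P)\,.
\]
By \eqref{e:squares}, the sum of these terms acts on singlets as $\frac16H_K-\frac16\sum_q\left(X_q+(1+\xi)Z_q\right)$, plus a constant. The term $V_2$ cancels the one-body part. Therefore
\[
H_2=\tfrac16H_K+c_L+\sum_iR_i\,,
\]
where $c_L$ is a number and there are at most $CL^3$ terms $R_i$. Each $R_i$ is local and bounded, and satisfies $P_iR_iP_i=0$, where $P_i$ is the singlet projection on its support.

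This identity persists for $R_i^{(s)}$, since $P_i$ commutes with $\cM$. It implies
\[
\operatorname{Re}R_i^{(s)}\geqslant-C_\mu\left(\lambda^{-1}(1-P_i)+\lambda\right).
\]
Likewise $y_{e,0}^{(s)}$ is annihilated on both sides by the singlet projection of its two tetrahedra, so $\operatorname{Re}V_{1,0}^{(s)}\geqslant-C_\mu\cE$. Together with $H_0\geqslant\cE$, these bounds give
\[
\operatorname{Re}\widetilde H^{(s)}\geqslant(1-C_\mu\lambda)\,\cE+\lambda^2\left(\tfrac16H_K+c_L\right)-C_\mu\lambda^2(\lambda+\varepsilon)L^3\,.
\]
On the other hand, testing $\widetilde H$ on a ground state of $H_K$ in which every tetrahedron is a singlet gives
\[
E_0\leqslant\lambda^2\left(\tfrac16E_K+c_L\right)+C\lambda^2(\lambda+\varepsilon)L^3\,.
\]
Now Proposition~\ref{p:gap} yields \eqref{e:twist}, with $\kappa'=\lambda^2\kappa/6$.
\end{proof}

Measuring all the $W_p$ in the Gibbs state produces a random set $\Phi$ of vortices.

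\begin{lem}\label{l:peierls}
For small $\varepsilon$ and $\lambda$, and large $\beta$ and $L$, every set $\Sigma$ of plaquettes satisfies $\operatorname{Prob}(\Sigma\subset\Phi)\leqslant300^{-|\Sigma|}$.
\end{lem}

\begin{proof}
We begin with a version of exponential localization \cite{FL}. Let $\psi$ be a normalized eigenvector of $H$ with energy $E\leqslant E_0+\kappa'L^3/32$. Then $\psi_s=e^{s\cM}e^T\psi$ is an eigenvector of $\widetilde H^{(s)}$ with eigenvalue $E$. By \eqref{e:twist},
\[
\frac d{ds}\log\|\psi_s\|=\frac{\lra{\psi_s,\cM\psi_s}}{\|\psi_s\|^2}\leqslant\frac{L^3}{16}\,.
\]
Hence $\|e^{\mu\cM}\psi\|=\|e^{-T^{(\mu)}}\psi_\mu\|\leqslant e^{3\mu L^3/32}$. If $\Pi$ projects onto $\cM\geqslant L^3/8$, it follows that $\|\Pi\psi\|^2\leqslant e^{-\mu L^3/16}$. The space has dimension at most $2^{48L^3}$, which bounds the number of the remaining eigenvectors. So
\[
\lra{\Pi}^{8/L^3}\leqslant\delta:=e^{-\mu/2}+2^{384}e^{-\beta\kappa'/4}\,.
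\]
Choose first $\mu$, then $\varepsilon$ and $\lambda$, and then $\beta_0$, so that $\delta\leqslant300^{-24}$.

Tile $\Lambda$ by blocks of $2\times2\times2$ cells. Let $1-Q_b$ project onto the states in which $W_p=1$ for the six plaquettes of the block $b$ and, in case (b), all its tetrahedra are singlets. Then $\vartheta(Q_b)=Q_{\vartheta b}$. In case (b) this holds because, by \eqref{e:swap}, $X_qP_q$ and $Z_qP_q$ are real combinations of permutations. Moreover $\prod_bQ_b\leqslant\Pi$. Proposition~\ref{p:chess} now shows that the product of any $m$ distinct $Q_b$ has expectation at most $\delta^m$.

Each plaquette lies inside a block for two of the eight possible tilings. So for some tiling at least $|\Sigma|/24$ blocks contain a plaquette of $\Sigma$. A vortex inside $b$ forces $Q_b=1$, and the lemma follows.
\end{proof}

Call two plaquettes adjacent if they are faces of a common cube, and split $\Phi$ into connected components. Call a component \emph{small} if it has fewer than $r$ plaquettes. A plaquette has ten neighbors, so it lies in at most $100^r$ connected sets of size $r$. By Lemma~\ref{l:peierls},
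\begin{equation}\label{e:large}
\operatorname{Prob}\left(\Delta\text{ contains a plaquette of a component that is not small}\right)\leqslant3D^3e^{-r}.
\end{equation}

We may assume $250r\leqslant D$, since otherwise \eqref{e:main} is trivial. Every cube has an even number of faces in a given component $\gamma$, so $\gamma$ is a cycle of the dual lattice. If it is small, it bounds a dual surface inside its bounding box. For every possible small $\gamma$, fix such a surface. This is a set $s(\gamma)$ of edges of $\Lambda$, and a plaquette has an odd number of edges in $s(\gamma)$ exactly when it belongs to $\gamma$.

For an outer bond $e$, let $f_e$ be the number of small components $\gamma$ of $\Phi$ with $e\in s(\gamma)$. For the other bonds let $f_e=0$. Then $f_e$ is a function of the $W_p$ within distance $5r$ of $e$. Define
\[
\widetilde B_e=(-1)^{f_e}B_e\,,\qquad \widetilde W_\Sigma=\prod_{p\in\Sigma}W_p\prod_{e\in\partial\Sigma}(-1)^{f_e}\,,
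\]
where $\Sigma$ is a rectangle of plaquettes. The $W_p$ commute with all bond operators, so the $\widetilde B_e$ are self-adjoint unitaries that obey \eqref{e:comm}. The operator $\widetilde W_\Sigma$ is a phase times the product of the $\widetilde B_e$ around the boundary of $\Sigma$. The small components cancel in $\widetilde W_\Sigma$, and therefore
\begin{equation}\label{e:one}
\widetilde W_\Sigma=1\quad\text{if $\Sigma$ meets only small components of $\Phi$.}
\end{equation}

Let $\ell=10r$. In the plane $x_3=0$ take the two rectangles
\[
\Sigma_2=[0,10\ell]\times[0,20\ell]\,,\qquad \Sigma_3=[-10\ell,0]\times[0,20\ell]\,,
\]
and let $\Theta=\frac14(1+\widetilde W_{\Sigma_2})(1+\widetilde W_{\Sigma_3})$.

\begin{lem}\label{l:stat}
Let $U\Omega$ be a vector as in the definition of $\mathcal S_r$. Then $\lra{U\Omega,\Theta\,U\Omega}\leqslant23/24$.
\end{lem}

\begin{proof}
The operators $\widehat B_e=U^*\widetilde B_eU$ obey \eqref{e:comm}, and each is supported within distance $\ell$ of $e$. For $j=2,3$ let $\widehat W_j=U^*\widetilde W_{\Sigma_j}U$ and $\pi_j=\frac12\lra{\Omega,(1-\widehat W_j)\Omega}$. It suffices to prove that $\pi_2+\pi_3\geqslant1/12$.

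The boundaries of the rectangles lift to three paths in $\Gamma_k$ that share only their two end vertices. Path $1$ is the common side, and paths $1$ and $j$ together bound $\Sigma_j$. Cut path $i$ in the cell $m_i$ where it crosses $x_2=10\ell$. Let $A_i$ and $A_i'$ be the products of the $\widehat B_e$ over its lower and upper parts. The lower parts share one end vertex, so by \eqref{e:comm}
\begin{equation}\label{e:anti}
A_iA_j=-A_jA_i\qquad\text{for }i\neq j\,.
\end{equation}
Let $R_i$ be the cube of radius $\ell$ about $m_i$. The supports of $A_i$ and $A'_j$ meet only if $i=j$, and then only inside $R_i$. Also $R_i$ has distance at least $8\ell$ from the support of $A_j$ when $j\neq i$.

Fix $j\in\{2,3\}$ and let $\chi=A_1A_j\Omega$. For some phase $z$ one has $A_1A_j=zA_1'A_j'\widehat W_j$. Hence
\[
\|\chi-zA_1'A_j'\Omega\|^2=4\pi_j\,.
\]
The vector $\chi$ agrees with $\Omega$ outside the support of $A_1A_j$, and $A_1'A_j'\Omega$ agrees with $\Omega$ outside the support of $A_1'A_j'$. Let $P_{\rm out}$ project onto the state $\Omega$ in all cells outside $R_1\cup R_j$. Then
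\begin{equation}\label{e:out}
\lra{\chi,P_{\rm out}\chi}\geqslant1-4\pi_j\,.
\end{equation}

The factors of $A_i$ commute up to signs. So if $O$ is supported in $R_i$, then $A_i^*OA_i$ is supported within distance $4\ell$ of $m_i$. Since $\Omega$ is a product, the restriction of $\chi$ to $R_1\cup R_j$ equals $\rho_1\otimes\rho_j$, where $\rho_i$ is the restriction of $A_i\Omega$ to $R_i$. By \eqref{e:out}, $\rho_1\otimes\rho_j$ has an eigenvalue at least $1-4\pi_j$, and then so do both factors.

Let $\phi_i$ be a top eigenvector of $\rho_i$. Let $O_i$ be a unitary on $R_i$ that maps the factor of $\Omega$ to $\phi_i$. \emph{The operator $O_1$ does not depend on $j$.} The projections onto $\phi_1$ and $\phi_j$ commute with each other and with $P_{\rm out}$. Each of the three has expectation at least $1-4\pi_j$ in $\chi$, and their product projects onto $O_1O_j\Omega$. Therefore
\[
|\lra{\Omega,Y_j\Omega}|^2\geqslant1-12\pi_j\,,\qquad\text{where}\quad Y_j=(O_1^*A_1)(O_j^*A_j)\,.
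\]

By \eqref{e:anti} the three unitaries $O_i^*A_i$ anticommute, and so $Y_2$ and $Y_3$ anticommute. Multiply them by phases to make their expectations $a_2,a_3$ non-negative. Their real parts are anticommuting contractions, so the square of $a_2\operatorname{Re}Y_2+a_3\operatorname{Re}Y_3$ is at most $a_2^2+a_3^2$. The expectation of this operator is $a_2^2+a_3^2$, whence $a_2^2+a_3^2\leqslant1$. Thus $2-12(\pi_2+\pi_3)\leqslant1$.
\end{proof}

\noindent\textit{Completion of the proof of Theorem~\ref{t:main}.}
The operators $\Theta$ and $U^*\Theta U$ are supported in a cube of side $25\ell=250r$. Place $M=\lfloor D/250r\rfloor^3$ disjoint cubes of this size in $\Delta$, repeat the construction in each, and let $\mathcal P$ be the product of the resulting projections $\Theta$. By \eqref{e:large} and \eqref{e:one},
\[
\Tr(\rho_\beta\mathcal P)\geqslant1-3D^3e^{-r}.
\]
In the vector $U\Omega$ the expectation of $\mathcal P$ factorizes over the cubes, so by Lemma~\ref{l:stat} it is at most $(23/24)^M$. This bound extends to all of $\mathcal S_r$ by convexity. Subtracting the two bounds gives \eqref{e:main}.
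\end{proof}

\section{Absence of Magnetic Order}\label{s:mag}

The entanglement in the Heisenberg model is not accompanied by magnetic order.

\begin{thm}[\bf Decay of Spin Correlations]\label{t:mag}
There is a constant $t_0$ such that the following holds for $H=H_\lambda$ with $\lambda$ sufficiently small, and for $t_0\leqslant\beta\leqslant\infty$. If the spins $i,j$ lie in the cells $x,y$, then
\[
|\lra{\bs_i\cdot\bs_j}|\leqslant9\,e^{-\dist(x,y)}.
\]
\end{thm}

\begin{proof}
We may take $x\neq y$ and $\beta<\infty$. Divide the time circle into $M$ intervals $I_1,\dots,I_M$ of equal length $t\in[t_0,2t_0]$, and insert $\sigma^a_i\sigma^a_j$ between $I_M$ and $I_1$. For a cell $z$, let $P_z$ be the product of its $P_q$.

Expand in a Dyson series around $H_0$, and insert $1=P_z+(1-P_z)$ for every cell between consecutive vertices. Call $(z,I)$ \emph{good} if $P_z$ is selected throughout $I$, and \emph{bad} otherwise. Being good is a block observable, namely the limit of insertions of $P_z$ along finer and finer partitions of $I$. Call two pairs $(z,I)$ neighbors if they differ by one lattice step in space or by one interval in time.

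Since $P_x\sigma_i^aP_x=0$, at least one of $(x,I_1)$ and $(x,I_M)$ is bad. Let $\mathcal C$ be the connected cluster of bad pairs that contains it.

\emph{A term vanishes unless $\mathcal C$ contains $(y,I_1)$ or $(y,I_M)$.} To see this, let a rotation $g$ act during each interval $I$ on the cells $z$ with $(z,I)\in\mathcal C$. A vertex that joins two cells vanishes if either of them is good. So every remaining vertex has all its cells inside $\mathcal C$ or all outside, and it commutes with $g$. Where a cell enters or leaves $\mathcal C$, it is in a singlet, on which $g$ acts trivially. We can therefore move $g$ once around the trace. If $\mathcal C$ avoids the two pairs above, this rotates $\sigma_i^a$ and leaves $\sigma_j^a$ fixed. The average over $g$ is zero.

Now fix $\mathcal C$, with $n$ elements. Its contribution is the expectation with $\mathcal C$ bad, its at most $8n$ outer neighbors good, and no other condition. Apply Proposition~\ref{p:chess} with single cells as blocks. In each resulting trace, all cells obey the same condition during a given interval. Let $\mathcal T_{\rm good}$ and $\mathcal T_{\rm bad}$ be the corresponding evolutions over time $t$.

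In $\mathcal T_{\rm bad}$, a cell touched by no vertex contributes a factor at most $e^{-t}$. For a touched cell write bad $=1-$ good. A term with $m$ vertices touches at most $2m$ cells. Hence
\[
\|\mathcal T_{\rm good}\|\leqslant e^{C\lambda tL^3},\qquad \|\mathcal T_{\rm bad}\|\leqslant\sum_{m\geqslant0}\frac{(4C\lambda tL^3)^m}{m!}\,e^{-t(L^3-2m)}=e^{-tL^3+4C\lambda te^{2t}L^3}.
\]
Use H\"older's inequality over the $M$ intervals, with the Schatten norm $\|\cdot\|_M$. An interval without a condition contributes $\|e^{-tH}\|_M=(\Tr e^{-\beta H})^{1/M}$, which cancels against the normalization. For the other intervals use
\[
\|\mathcal T\|_M\leqslant2^{48L^3}\|\mathcal T\|\,,\qquad(\Tr e^{-\beta H})^{1/M}\geqslant e^{-tE_0}\geqslant e^{-C\lambda tL^3}.
\]
Let $\lambda$ be small, depending on $t_0$, and take the $L^3$-th root. Each good pair then costs at most $2^{49}$, and each bad pair costs at most $2^{49}e^{-t_0}$. So $\mathcal C$ contributes at most $(2^{441}e^{-t_0})^n$ in absolute value.

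There are at most $2(8e)^n$ clusters of size $n$, and only those with $n\geqslant\dist(x,y)$ contribute. Choose $t_0$ so that $8e\cdot2^{441}e^{-t_0}\leqslant e^{-2}$. Summing over $n$ and over $a=1,2,3$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} P.~W. Anderson, Resonating valence bonds: a new kind of insulator?, Mater. Res. Bull. \textbf{8} (1973), 153.

\bibitem{BLMT} A.~Bakshi, A.~Liu, A.~Moitra and E.~Tang, High-temperature Gibbs states are unentangled and efficiently preparable, arXiv:2403.16850.

\bibitem{BDLT} S.~Bravyi, D.~P. DiVincenzo, D.~Loss and B.~M. Terhal, Quantum simulation of many-body Hamiltonians using perturbation theory with bounded-strength interactions, Phys. Rev. Lett. \textbf{101} (2008), 070503.

\bibitem{CF} A.~Chapman and S.~T. Flammia, Characterization of solvable spin models via graph invariants, Quantum \textbf{4} (2020), 278.

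\bibitem{CJLP} S.~Chesi, A.~Jaffe, D.~Loss and F.~L. Pedrocchi, Vortex loops and Majoranas, J. Math. Phys. \textbf{54} (2013), 112203.

\bibitem{CM} T.~Cubitt and A.~Montanaro, Complexity classification of local Hamiltonian problems, SIAM J. Comput. \textbf{45} (2016), 268.

\bibitem{DLS} F.~J. Dyson, E.~H. Lieb and B.~Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. \textbf{18} (1978), 335.

\bibitem{Esch} T.~Eschmann et al., Thermodynamic classification of three-dimensional Kitaev spin liquids, Phys. Rev. B \textbf{102} (2020), 075125.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon, Phase transitions and reflection positivity. I, Commun. Math. Phys. \textbf{62} (1978), 1.

\bibitem{FL} J.~Fr\"ohlich and E.~H. Lieb, Phase transitions in anisotropic lattice spin systems, Commun. Math. Phys. \textbf{60} (1978), 233.

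\bibitem{GP} L.~Goller and M.~Porta, Stability of the $\pi$-flux phase for $\mathbb Z_2$ lattice gauge theory coupled to fermionic matter, arXiv:2501.10065.

\bibitem{Has} M.~B. Hastings, Topological order at nonzero temperature, Phys. Rev. Lett. \textbf{107} (2011), 210501.

\bibitem{JP} A.~Jaffe and F.~L. Pedrocchi, Reflection positivity for Majoranas, Ann. Henri Poincar\'e \textbf{16} (2015), 189.

\bibitem{KAV} I.~Kimchi, J.~G. Analytis and A.~Vishwanath, Three-dimensional quantum spin liquids in models of harmonic-honeycomb iridates and phase diagram in an infinite-$D$ approximation, Phys. Rev. B \textbf{90} (2014), 205126.

\bibitem{Kit} A.~Kitaev, Anyons in an exactly solved model and beyond, Ann. Phys. \textbf{321} (2006), 2.

\bibitem{LW} M.~Levin and X.-G. Wen, Fermions, strings, and gauge fields in lattice spin models, Phys. Rev. B \textbf{67} (2003), 245316.

\bibitem{LLY} Z.~Li, D.~Lee and B.~Yoshida, How much entanglement is needed for emergent anyons and fermions?, arXiv:2405.07970.

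\bibitem{Lieb} E.~H. Lieb, Flux phase of the half-filled band, Phys. Rev. Lett. \textbf{73} (1994), 2158.

\bibitem{LL} E.~H. Lieb and M.~Loss, Fluxes, Laplacians, and Kasteleyn's theorem, Duke Math. J. \textbf{71} (1993), 337.

\bibitem{MN} N.~Macris and B.~Nachtergaele, On the flux phase conjecture at half-filling: an improved proof, J. Stat. Phys. \textbf{85} (1996), 745.

\bibitem{MS} S.~Mandal and N.~Surendran, Exactly solvable Kitaev model in three dimensions, Phys. Rev. B \textbf{79} (2009), 024426.

\bibitem{NUM} J.~Nasu, M.~Udagawa and Y.~Motome, Vaporization of Kitaev spin liquids, Phys. Rev. Lett. \textbf{113} (2014), 197205.

\bibitem{Wang} F.~Wang, Realization of the exactly solvable Kitaev honeycomb lattice model in a spin-rotation-invariant system, Phys. Rev. B \textbf{81} (2010), 184416.

\bibitem{Zhou} S.-T. Zhou, M.~Cheng, T.~Rakovszky, C.~von Keyserlingk and T.~D. Ellison, Finite-temperature quantum topological order in three dimensions, arXiv:2503.02928.

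\end{thebibliography}

\end{document}
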